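\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage{fullpage,hyperref}

\newcommand{\on}{\operatorname}
\newcommand{\Av}{\on{Av}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Heis}{\on{Heis}}
\newcommand{\Sp}{\on{Sp}}
\renewcommand{\mod}{\text{\textendash}\on{mod}}
\newcommand{\bA}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bK}{\mathbf K}
\newcommand{\sA}{\mathscr A}
\newcommand{\sC}{\mathscr C}
\newcommand{\sD}{\mathscr D}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sH}{\mathscr H}
\newcommand{\sN}{\mathscr N}
\newcommand{\sR}{\mathscr R}
\newcommand{\sW}{\mathscr W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
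\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Reduction to depth zero in local geometric Langlands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that categorical representations of a loop group with a given irregular class are equivalent to depth zero categorical representations of a twisted Levi subgroup, and that these blocks detect every categorical representation. Combined with the known tame correspondence, this gives a local geometric Langlands equivalence for $GL_n$ over every semisimple formal connection, however wildly ramified.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Frenkel and Gaitsgory \cite{FG} proposed that categories with an action of the loop group $G((t))$ should be classified by de Rham $\check G$-local systems on the punctured disc. See \cite{Gai} for a current formulation. The known equivalences in this direction, for nonabelian $G$, concern tame local systems. They include the theorem of Bezrukavnikov \cite{Bez}, its extension to arbitrary monodromy by Dhillon and Taylor \cite{DT}, and the localization theorem of Raskin and Yang \cite{RY}, which is proved by showing that the categories involved have depth zero. In this paper, we reduce the wild part of the classification to the tame part.

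On the spectral side this reduction is classical. A local system has an irregular class $Q$, and local systems of class $Q$ amount to tame local systems for a twisted form of the centralizer of $Q$. The class $Q$ also determines a twisted Levi subgroup $M$ of $G$ over $k((t))$, and a block $G((t))\mod_Q$ of the 2-category of $G((t))$-categories. Our main result, Theorem \ref{main}, is an equivalence
\[
G((t))\mod_Q\simeq M((t))\mod_{\text{depth }0}.
\]
It holds for every reductive $G$, every $Q$ and every level, and it matches the critical levels of the two groups. We also show that every nonzero $G((t))$-category meets one of these blocks after an extension of scalars. For $G=GL_n$, the group $M((t))$ is a product of loop groups of general linear groups. The tame theorems then apply to it, and give the spectral description of every block (Corollary \ref{gln}).

The closest earlier work is Yang's categorical Moy-Prasad theory \cite{Ya1}, as refined in \cite{RY}. It detects the leading term of $Q$. In \cite{Ya2}, Yang announces further papers, partly joint with Dhillon and Varshavsky, which are to build all categorical representations by induction from twisted Levi subgroups, and he proves a geometric input for them. To our knowledge those papers have not appeared. The subgroups we use are those of Yu \cite{Yu}, which Yi \cite{Yi} has studied in connection with opers. The $p$-adic models for our results are the exhaustion theorems of \cite{Kim,Fin} and the reductions to depth zero of \cite{HM,AFMO,DF}.

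We work one irregular class at a time, and do not describe how the blocks glue as $Q$ varies. We also do not compare our equivalence with the spectral action defined by fusion, or with Kac-Moody representations. For general $G$, a spectral description of all blocks still requires the tame correspondence for ramified quasi-split groups.

\subsection{Methods}

Each side of the equivalence is the 2-category of modules over a Hecke category, and the main task is to identify the two Hecke categories monoidally. Hecke algebras can be compared by generators and relations. For monoidal DG categories, that approach calls for infinitely many coherences, each involving Weil representations.

We avoid writing these down by degenerating $G$ to the normal cone of $M$. With a suitable central extension, this gives a family of loop groups over $\bA^1$ joining $G((t))$ to the semidirect product of $M((t))$ with a Heisenberg group. At the special fiber, the theorem is a form of the Stone-von Neumann theorem. We then show that the family of Hecke categories is constant. Constancy is a property, so it can be checked one wall of an apartment at a time, and at each wall only a constant finite-dimensional group is involved. The coherences come for free, because $\bA^1$ has the de Rham cohomology of a point. The bookkeeping by galleries follows the $p$-adic theory \cite{Mor,AFMO}.

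\subsection{Notation and Background}

The field $k$ is algebraically closed of characteristic $0$, as are all the extensions of $k$ that we consider. Put $F=k((t))$. Let $G$ be a connected reductive group over $k$, with maximal torus $T$ and Weyl group $W$. Fix a nondegenerate invariant form on $\fg$, and identify $\fg((t))$ with its continuous dual by $\langle A,u\rangle=\on{Res}\,(A,u)\,dt/t$.

Our conventions on DG categories and strong actions are those of \cite{RY,Ya1}. Subcategories are full and closed under colimits and shifts. We fix a level $\kappa$ and omit it from the notation. It is canonically trivial on pro-unipotent subgroups. We trivialize it on parahoric subgroups as needed. Two such trivializations differ by a character D-module, which will not affect any argument.

Suppose $K$ is a pro-unipotent open subgroup and $A\in\fg((t))$ restricts to a character of $\fk$. We write $\sC^{K,A}\subseteq\sC$ for the twisted invariants. The right adjoint $\Av^{K,A}$ of this inclusion is convolution with an idempotent $\delta_{K,A}$. A D-module vanishes if its $!$-fibers at all field-valued points do. If it is equivariant for $(K',A')$ on the left and $(K,A)$ on the right, its fiber at $g$ vanishes unless
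\[
(A'+\fk'^{\perp})\cap\Ad_g(A+\fk^\perp)\neq\varnothing.
\]
We call such points $g$ \emph{relevant}.

\section{Moy-Prasad Preliminaries}

\subsection{Polar data}

For $x\in X_*(T)\otimes\mathbb R$, let $\fg_{x,a}$ be the sum of the spaces $\fg_\alpha t^i$ with $\langle\alpha,x\rangle+i=a$. Here $\alpha=0$ is allowed. This grading defines lattices $\fg_{x,\geq a}$ and $\fg_{x,>a}$ in $\fg((t))$, and we use the same subscripts for graded subspaces. The parahoric subgroup at $x$ is $P_x=L_x\ltimes U_x$, where $L_x$ and $U_x$ have Lie algebras $\fg_{x,0}$ and $\fu_x=\fg_{x,>0}$. The dual of $\fu_x$ is $\fg((t))/\fg_{x,\geq0}$.

Suppose $ex\in X_*(T)$ for a positive integer $e$. Put $s=t^{1/e}$ and $\vartheta=(ex)(\zeta)$, with $\zeta$ a primitive $e$th root of unity. Conjugation by $t^x$ identifies $G((t))$ with the group of $h\in G((s))$ satisfying $h(\zeta s)=\vartheta h(s)\vartheta^{-1}$. We call this description \emph{ramified coordinates}. In it, $L_x$ is the identity component of $G^\vartheta$, and $\fg_{x,a}$ is $t^a$ times an eigenspace of $\vartheta$ in $\fg$.

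\begin{definition}
An \emph{irregular class} is a Galois-stable $W$-orbit of finite sums $\sum_{d>0}Q_dt^{-d}$, with $d\in\mathbb Q$ and $Q_d\in\ft$. A \emph{polar datum} is a rational point $x$ together with a finite sum $X=\sum_{d>0}X_d$ of commuting semisimple elements $X_d\in\fg_{x,-d}$.
\end{definition}

Under $\ft\simeq\ft^*=\check\ft$, irregular classes are the irregular parts of $\check G$-local systems on the punctured disc. In ramified coordinates, a polar datum reads $\sum\bar X_dt^{-d}$ with commuting semisimple $\bar X_d\in\fg$, so it has an irregular class. Every class $Q$ arises in this way. Indeed, write $Q(\zeta s)=wQ(s)$, lift $w$ to an element of finite order in $G$, conjugate the lift into $T$, and write it as $(ex)(\zeta)$ after enlarging $e$.

Fix a polar datum. Let $M\subseteq G_F$ be the centralizer of $X$, let $\fm\subseteq\fg((t))$ be its Lie algebra, and let $M((t))$ be its loop group. In ramified coordinates, $M$ is a twist of the Levi subgroup $\bar M\subseteq G$ centralizing the $\bar X_d$. After conjugating by $L_x$, we may and always will assume that $T$ contains a maximal torus $S$ of the centralizer of $X$ in $L_x$. Put
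\[
\sA=x+X_*(S)\otimes\mathbb R.
\]
For all $y\in\sA$ we have $X_d\in\fg_{y,-d}$. Let $L_y^M$ be the connected group with Lie algebra $\fm_{y,0}$, and put $P_y^M=L_y^M\ltimes\exp(\fm_{y,>0})$. The degree of an $S$-fixed vector does not depend on $y$, so $S$ is a maximal torus of each $L_y^M$.

We use the following facts from Bruhat-Tits theory \cite{KP}, for which see also \cite[Section 2]{Ya2}. The extended building of $M$ has a canonical image in that of $G$. The space $\sA$ is an apartment in it, and the $P_y^M$ are the corresponding parahoric subgroups. Let $\sN$ be the normalizer of $S$ in $M(F)$. It acts on $\sA$, with $\Ad_n\fg_{y,\geq a}=\fg_{ny,\geq a}$, and $M(F)=P_{y'}^M\,\sN\,P_y^M$ for all $y,y'\in\sA$.

\subsection{Yu's subgroups}

For $r>0$, let $\fq^r$ be the image of $\on{ad}X_r$ on the common centralizer of the $X_d$ with $d>r$. Put $\fq=\bigoplus_r\fq^r$. Then $\fg((t))=\fm\oplus\bigoplus_r\fq^r$ is an orthogonal, graded, $M$-stable decomposition, and $\on{ad}X$ maps $\fq^r_{y,\geq a}$ bijectively onto $\fq^r_{y,\geq a-r}$. The form
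\[
\omega(u,v)=\langle X,[u,v]\rangle
\]
on $\fq$ is the residue of an $M$-invariant symplectic form over $F$. For $y\in\sA$, set
\[
\Lambda_y=\bigoplus_r\fq^r_{y,\geq r/2},\qquad
\Lambda_y^+=\bigoplus_r\fq^r_{y,>r/2},\qquad
V_y=\Lambda_y/\Lambda_y^+.
\]
The $\omega$-orthogonal of $\Lambda_y^+$ is $\Lambda_y$, so $V_y$ is a finite-dimensional symplectic space. Define
\[
\fj_y=\fm_{y,>0}\oplus\Lambda_y^+,\qquad \fk_y=\fm_{y,\geq0}\oplus\Lambda_y.
\]
The bracket $[\fq^r,\fq^{r'}]$ lies in the sum of $\fm$ and the $\fq^{r''}$ with $r''\leq\max(r,r')$. Hence $[\Lambda_y,\Lambda_y]\subseteq\fj_y$. It follows that $\fk_y$ is a subalgebra, that $\fj_y$ is an ideal in it, and that $X$ vanishes on $[\fk_y,\fj_y]$. Let $J_y\subseteq K_y$ be the corresponding connected subgroups.

For any $G((t))$-category $\sC$, the action of $K_y$ on $\sC^{J_y,X}$ amounts to an action of
\[
R_y=L_y^M\ltimes\Heis(V_y).
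\]
Here and below, the center of a Heisenberg group always acts through the exponential character.

\begin{lemma}\label{splitting}
Let $y\in\sA$.
\begin{enumerate}
\item Let $\rho\geq0$, and assume $X_d=0$ for $d\leq\rho$. Every element of $X+\fg_{y,\geq-\rho}$ is $U_y$-conjugate to an element of $X+\fm_{y,\geq-\rho}$. If $\rho=0$, the conjugating element can be taken in $J_y$.
\item The group $K_y$ acts transitively on the image of $X+\fj_y^\perp$ in $\fu_y^*$.
\item Let $(J'_{y'},X')$ come from a second polar datum. Every point relevant for $(J'_{y'},X')$ and $(J_y,X)$ lies in $K'_{y'}gK_y$ for some $g$ with $\Ad_gX=X'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $r_0>\rho$ be the least $r$ with $\fq^r\neq0$. Suppose that the $\fq$-component $E$ of our element has degree at least $a\geq-\rho$. Conjugate by $\exp(u)$, where $u\in\bigoplus_r\fq^r_{y,\geq a+r}$ satisfies $[X,u]=E$. The new $\fq$-component has degree at least $a+r_0-\rho$. Iterating gives the claim. If $\rho=0$, each $u$ lies in $\Lambda_y^+$.

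(2) The image is an affine space with tangent space $[\Lambda_y,X]$. So the orbit of $X$ under the unipotent group $K_y\cap U_y$ is open in it. Such an orbit is also closed.

(3) By (1) and (2), each element of $X+\fj_y^\perp$ is $K_y$-conjugate to some $X+Y$ with $Y\in\fm_{y,\geq0}$. In a faithful representation, $Y$ commutes with $X$ and has integral eigenvalues. Thus $X$ acts on each generalized eigenspace of $X+Y$ by the polar part of the eigenvalue, and so is determined by $X+Y$. An element conjugating $X+Y$ to $X'+Y'$ therefore conjugates $X$ to $X'$.
\end{proof}

\subsection{Walls}

Let $v$ be a homogeneous $S$-eigenvector of nonzero weight, lying in $\fm$ or in some $\fq^r$. Its degree is an affine function of $y\in\sA$. The locus where this function equals $0$ (for $v\in\fm$) or $r/2$ (for $v\in\fq^r$) is called a \emph{wall}. The walls form a locally finite $\sN$-stable arrangement. Points on no wall are called \emph{generic}, and we identify a generic point with its chamber.

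For generic $y$, the group $P_y^M$ is an Iwahori subgroup and $L_y^M=S$. The space $V_y$ is then fixed by $S$ and independent of $y$. We denote it by $V_\circ$, and put
\[
R_\circ=S\times\Heis(V_\circ),\qquad\sR=D(R_\circ).
\]

Let $z\in\sA$ be arbitrary and let $y$ be a generic point close to $z$. Then $J_z\subseteq J_y\subseteq K_z$. Passing from $(J_z,X)$-invariants to $(J_y,X)$-invariants means taking invariants for the subgroup $\bar J_y=N_y\ltimes h_y$ of $R_z$. Here $N_y\subseteq L_z^M$ and $h_y\subseteq V_z$ are given by the $S$-weights that are positive on $y-z$.

By Lemma \ref{svn}, every $R_z$-category has the form $\sW(V_z)\otimes\sD$, where $\sW(V_z)$ is the Weil category and $\sD$ is an $L_z^M$-category.

\begin{lemma}\label{wall}
Let $\sC=\sW(V_z)\otimes\sD$, and put $y'=2z-y$.
\begin{enumerate}
\item We have $\sC^{\bar J_y}\simeq\sW(V_\circ)\otimes\sD^{N_y}$, and this subcategory generates $\sC$ under $R_z$.
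\item The identifications in (1) can be chosen naturally in $\sC$ and weakly $S$-equivariantly, so that $\Av^{\bar J_{y'}}:\sC^{\bar J_y}\to\sC^{\bar J_{y'}}$ becomes $\on{id}\otimes\Av^{N_{y'}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $V_z=(h_y\oplus h_{y'})\oplus V_\circ$. Thus $\sW(V_z)^{h_y}\simeq\sW(V_\circ)$, and $N_y$ acts trivially on this category by (W2) of the appendix. This gives the formula in (1). Generation holds because $\sD^{N_y}$ generates $\sD$ under $L_z^M$ \cite[Corollary 2.9]{RY}.

For (2), write $\Av^{\bar J_{y'}}=\Av^{N_{y'}}\Av^{h_{y'}}$. The functor $\Av^{h_{y'}}$ acts on the Weil factor alone. There it takes one Fock module of $h_y\oplus h_{y'}$ to a shift of the other, so it is an equivalence $\sW(V_z)^{h_y}\to\sW(V_z)^{h_{y'}}$. After this, $N_{y'}$ acts only on $\sD$.
\end{proof}

\section{Hecke categories}

\subsection{The blocks}

Let $Q$ be an irregular class, and choose a polar datum $(x,X)$ of class $Q$ with $x$ generic.

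\begin{definition}
For a $G((t))$-category $\sC$, let $\sC_Q$ be the smallest $G((t))$-stable subcategory containing $\sC^{J_x,X}$. The \emph{block} $G((t))\mod_Q$ is the 2-category of those $\sC$ with $\sC=\sC_Q$.
\end{definition}

For $Q=0$, this is the depth zero block, by \cite[Theorem 2.11]{RY}.

\begin{lemma}
The subcategory $\sC_Q$ depends only on $Q$. Equivariant functors between categories in distinct blocks are zero.
\end{lemma}

\begin{proof}
By Lemma \ref{wall}(1), $\sC_Q$ does not change when $x$ crosses a wall. Two elements $X,X'$ of class $Q$ are conjugate over $\bar F$. They are then conjugate over $F$, since $H^1(F,M)$ is trivial by Steinberg's theorem. This conjugation identifies the buildings of their centralizers, and $M(F)$ acts transitively on apartments. The first claim follows.

If $X'$ has a different class, Lemma \ref{splitting}(3) shows that there are no relevant points. So $\Av^{J'_{x'},X'}$ kills $\sC_Q$, which gives the second claim.
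\end{proof}

Let $\tau$ be the twisting with which $M((t))$ acts on the Weil category $\sW(\fq)$. It is $-1/2$ times the determinant twisting of $\fq$ (Section \ref{ss:weil}). We always equip $M((t))$ with the level
\[
\kappa_M=\kappa|_{M((t))}-\tau.
\]
The critical level is $-1/2$ times the determinant twisting of the adjoint representation. So $\kappa_M$ is critical when $\kappa$ is.

Put $I^+=\exp(\fm_{x,>0})$, the pro-unipotent radical of an Iwahori subgroup of $M((t))$. An $M((t))$-category has \emph{depth zero} if it is generated by its $I^+$-invariants. Write $\sH_M=D(I^+\backslash M((t))/I^+)$. Finally, choose a Lagrangian $\ell\subseteq V_\circ$, and let $H\subseteq K_x$ be the subgroup with Lie algebra $\fj_x\oplus\ell$.

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $G$ be a connected reductive group and $\kappa$ any level.
\begin{enumerate}
\item For each irregular class $Q$, there is a monoidal equivalence
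\[
D(H,X\backslash G((t))/H,X)\simeq\sH_M.
\]
\item There is an equivalence of 2-categories
\[
G((t))\mod_Q\simeq M((t))\mod_{\text{\rm depth }0}.
\]
If $\sC$ corresponds to $\sD$, then $\sC^{H,X}\simeq\sD^{I^+}$ compatibly with (1).
\item For each nonzero $G((t))$-category $\sC$, there are an extension $k'$ of $k$ and an irregular class $Q$ over $k'$ with $(\sC\otimes_kk')_Q\neq0$.
\end{enumerate}
\end{theorem}

We deduce the theorem from three lemmas, which are proved in the next three sections. Put
\[
\sH=D(J_x,X\backslash G((t))/J_x,X).
\]
Let $\sH^{\on{lin}}$ be the Hecke category of $M((t))\ltimes\Heis(\fq)$, at level $\kappa|_{M((t))}$, with respect to the subgroup $I^+\ltimes\Lambda_x^+$. Both contain $\sR$ as a monoidal subcategory.

\begin{lemma}\label{exhaustion}
If $\sC\neq0$, then over some extension of $k$ there is a polar datum $(y,X)$ with $\sC^{J_y,X}\neq0$.
\end{lemma}

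\begin{lemma}\label{descent}
Taking invariants gives equivalences
\[
G((t))\mod_Q\simeq\sH\mod,\qquad M((t))\mod_{\text{\rm depth }0}\simeq\sH_M\mod.
\]
\end{lemma}

\begin{lemma}\label{constancy}
There is a monoidal equivalence $\sH\simeq\sH^{\on{lin}}$ restricting to the identity on $\sR$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{svn}, the categories acted on by $M((t))\ltimes\Heis(\fq)$ are the $\sW(\fq)\otimes\sD$ with $\sD$ an $M((t))$-category at level $\kappa_M$. By (W2), their invariants for $I^+\ltimes\Lambda_x^+$ are $\sW(V_\circ)\otimes\sD^{I^+}$. Passing to natural endofunctors and using Lemma \ref{constancy}, we get
\[
\sH\simeq\sH^{\on{lin}}\simeq\End(\sW(V_\circ))\otimes\sH_M.
\]
The idempotent of $\sR$ defined by $\ell$ corresponds to the projector onto $\sW(V_\circ)^\ell\simeq\on{Vect}$. Cutting by it gives (1). It also gives a Morita equivalence between $\sH$ and $\sH_M$, so (2) follows from Lemma \ref{descent}. Part (3) follows from Lemma \ref{exhaustion}, after moving $y$ to a generic point by Lemma \ref{wall}(1).
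\end{proof}

\subsection{The correspondence for $GL_n$}

Let $k=\mathbb C$, let $G=GL_n$, and take $\kappa$ critical. An irregular class $Q$ is now a Galois-stable multiset of $n$ polar parts. Choose representatives $q_i$ of the Galois orbits. Let $m_i$ be the multiplicity of $q_i$, and write $F(q_i)=\mathbb C((t_i))$. Then
\[
M((t))=\prod_iGL_{m_i}((t_i)).
\]
The level $\kappa_M$ is critical, hence integral, and we identify it with level zero.

Put $\check M=\prod_iGL_{m_i}$, with Borel subgroup $\check B$ and Cartan $\check S$. By the Levelt-Turrittin theorem, local systems of class $Q$ are the direct sums $\bigoplus_i\pi_{i,*}(e^{q_i}\otimes E_i)$. Here $\pi_i$ is the ramified cover given by $F(q_i)$, and $E_i$ is regular singular of rank $m_i$. The monodromy of the $E_i$ identifies the groupoid of these local systems with that of the $\mathbb C$-points of the adjoint quotient $\check M/\check M$. In particular, a semisimple local system $\sigma$ is given by a class $Q$ and an element $\lambda\in\check S$, up to the Weyl group of $\check M$.

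Let $G((t))\mod_\sigma$ be the 2-category of those $\sC$ which are generated by the $\lambda$-monodromic objects of $\sC^{H,X}\simeq\sD^{I^+}$. Let $\on{St}_\sigma$ be the formal completion of the Steinberg stack
\[
\check B/\check B\underset{\check M/\check M}{\times}\check B/\check B
\]
along its fiber over $(\lambda,\lambda)\in\check S\times\check S$.

We quote the tame correspondence in the following form. It is obtained from \cite{DT} by fixing the generalized monodromy and applying the Riemann-Hilbert correspondence. The case $\lambda=1$ is due to Bezrukavnikov \cite{Bez}.

\begin{theorem}[\cite{Bez,DT}]\label{tame}
The subcategory of $\sH_M$ of objects that are $\lambda$-monodromic on both sides is monoidally equivalent to $\on{IndCoh}(\on{St}_\sigma)$ under convolution.
\end{theorem}

\begin{corollary}\label{gln}
For every semisimple rank $n$ local system $\sigma$ on the punctured disc,
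\[
GL_n((t))\mod_\sigma\simeq\on{IndCoh}(\on{St}_\sigma)\mod.
\]
\end{corollary}

\begin{proof}
By Theorem \ref{main}, the left side consists of the $M((t))$-categories generated by $\lambda$-monodromic $I^+$-equivariant objects. As noted in Section \ref{ss:descent-reduction}, these are the modules over the monodromic Hecke category. Now apply Theorem \ref{tame}.
\end{proof}

The right side is the spectral 2-category which the conjecture assigns to the local systems with semisimplification $\sigma$. The same argument applies to any $G$ when $Q$ is unramified, since $M$ is then split.

\section{Exhaustion}

\subsection{Reduction step}

Fix $\sC\neq0$. We first attach to $\sC$ a support in the sense of the orbit method. Let $U$ be a pro-unipotent open subgroup, and let $A\in\fg((t))$ have coefficients in some extension of $k$. A \emph{polarization} of $A$ in $U$ is a subgroup $P$ whose Lie algebra is maximal isotropic in $\fu$ for the form $\langle A,[-,-]\rangle$. Say that $A\in\Sigma_U$ if $\sC^{P,A}\neq0$ for some polarization $P$. This depends only on $A|_\fu$.

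\begin{lemma}\label{support}
\begin{enumerate}
\item If $A\in\Sigma_U$, then $\sC^{P,A}\neq0$ for every polarization $P$.
\item Let $U'\subseteq U$ be open and normal. Then $\Sigma_U\subseteq\Sigma_{U'}$. Conversely, if $A\in\Sigma_{U'}$, then $A+\fu'^\perp$ meets $\Sigma_U$ over some extension field.
\end{enumerate}
\end{lemma}

\begin{proof}
We may work in a finite-dimensional quotient of $U$.

(1) Let $P_1,P_2$ be polarizations, and put $\delta_i=\delta_{P_i,A}$. The $P_1$-orbit of $A$ in $\fu^*$ is open and closed in $A+\fp_1^\perp$, so equals it. The stabilizer of $A$ is connected, hence contained in $P_1$. Thus the points of $U$ relevant for $(P_1,A)$ on both sides lie in $P_1$, and
\[
\delta_1\star\delta_2\star\delta_1\simeq E\otimes\delta_1
\]
for some complex $E$. Taking the fiber at the identity, we find that $E$ is a shift of the de Rham cohomology of the affine space $P_1P_2$. So $E\neq0$, and $\Av^{P_2,A}$ is conservative on $\sC^{P_1,A}$.

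(2) Choose a complete flag of ideals $\fu_i$ of $\fu$ passing through $\fu'$. Let $\fp_i$ be the sum, over $j\leq i$, of the radicals of $\langle A,[-,-]\rangle$ on $\fu_j$. By Vergne's construction \cite[Section 1.12]{Dix}, $\fp_i$ polarizes $A$ in $\fu_i$. Since the $\fp_i$ increase, (1) gives $\Sigma_U\subseteq\Sigma_{U'}$.

For the converse, we pass from $\fu_i$ to $\fu_{i+1}$. The subalgebra $\fp_{i+1}$ depends only on $A|_{\fu_i}$, because $[\fu_{i+1},\fu_{i+1}]\subseteq\fu_i$. If $\fp_{i+1}=\fp_i$, any extension of $A|_{\fu_i}$ will do. Otherwise $\fp_{i+1}\not\subseteq\fu_i$, and $P_{i+1}/P_i\simeq\mathbb G_a$ acts on the nonzero category $\sC^{P_i,A}$. By Fourier transform, this category is a module over $D(\bA^1)$, so it has a nonzero fiber at some field-valued point. That point specifies the required extension.
\end{proof}

Write $\Sigma_y=\Sigma_{U_y}$. Some congruence subgroup has nonzero invariants in $\sC$, so $\Sigma_0$ is nonempty by Lemma \ref{support}(2).

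It suffices to find a polar datum $(y,X)$ with $X\in\Sigma_y$. Indeed, the preimage of a Lagrangian of $V_y$ is a polarization of $X$ in $U_y$, and it contains $J_y$.

\subsection{Proof of Lemma \ref{exhaustion}}

Call $(x,X,\rho)$ an \emph{approximation} if $(x,X)$ is a polar datum over some extension field, $X_d=0$ for $d\leq\rho$, and $\Sigma_x$ meets $X+\fg_{x,\geq-\rho}$. The triple $(0,0,\rho)$ is an approximation for large $\rho$. We want one with $\rho=0$.

Given an approximation, consider the set of $(y,\rho')\in\sA\times[0,\rho]$ such that $\Sigma_y$ meets $X+\fg_{y,\geq-\rho'}$ over some extension. This set is a union of cells of a locally finite rational hyperplane arrangement. It is stable under $X_*(S)$, as one sees by conjugating by the elements $t^\beta$. It is also closed. Indeed, for $(y_1,\rho_1)$ near $(y,\rho')$, the group $U_y$ is normal in $U_{y_1}$ and $\fg_{y_1,\geq-\rho_1}\subseteq\fg_{y,\geq-\rho'}$, so Lemma \ref{support}(2) applies. Therefore $\rho'$ attains its minimum at a rational point $(y,\rho')$. If $\rho'=0$, we are done.

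Assume $\rho'>0$. By Lemma \ref{splitting}(1), $\Sigma_y$ contains an element of $X+Y+\fg_{y,>-\rho'}$ with $Y\in\fm_{y,-\rho'}$. In ramified coordinates we see that the Jordan components $Y_s,Y_n$ of $Y$ also lie in $\fm_{y,-\rho'}$. Put $X'=X+Y_s$.

Apply the graded Jacobson-Morozov theorem \cite{Vin} in the centralizer of $X'$. It gives a cocharacter $\beta$ of $L_y^M$ which fixes $X'$ and acts on $Y_n$ with weight $2$. After conjugating by $L_y^M$, we may assume $\beta\in X_*(S)$. Put $y'=y+\eta\beta$ for a small rational $\eta>0$. Then $(y',X')$ is a polar datum, and
\[
Y_n+\fg_{y,>-\rho'}\subseteq\fg_{y',\geq-\rho'+2\eta}.
\]
Now apply Lemma \ref{support}(2) to $U_y\subseteq U_{y'}$. It changes our element only by $\fg_{y,\geq0}$, and so shows that $(y',X',\rho'-2\eta)$ is an approximation.

Since $y'\in\sA$, minimality forces $Y_s\neq0$. So the exponent $-\rho'$ occurs in an eigenvalue of $X'$ in a fixed faithful representation of $G$. If that representation has dimension $n$, then $\rho'\in\frac1{n!}\mathbb Z$. The successive minima strictly decrease in this discrete set, so the process terminates. \qed

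\section{Descent}

\subsection{Reduction step}\label{ss:descent-reduction}

We adapt an argument of \cite{BGO}. Write $J=J_x$, $P=P_x$ and $U=U_x$. Let $K$ be the subgroup generated by $K_x$ and the centralizer of $X$ in $P$. It normalizes the pair $(J,X)$. We will prove that the action functor
\begin{equation}\label{action}
a:D(G((t)))\underset{K}{\otimes}\sC^{J,X}\to\sC
\end{equation}
has a continuous equivariant right adjoint $b$, compatible with equivariant functors in $\sC$.

Let us see why this suffices. If $\sC=\sC_Q$, the image of $a$ generates, so $b$ is conservative. By Barr-Beck, $\sC$ is the category of modules over the monad $ba$. Hence a functor in $G((t))\mod_Q$ is an equivalence as soon as it is one on $(J,X)$-invariants.

The functor of invariants $G((t))\mod_Q\to\sH\mod$ has the left adjoint $D(G((t))/J,X)\otimes_\sH-$. The unit is an equivalence, because invariants commute with tensor products. So the counit is an equivalence on invariants, and therefore an equivalence.

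The same reasoning applies to $M((t))$, with $I^+$ and $P_x^M$ in place of $J$ and $K$. There the right adjoint exists because $M((t))/P_x^M$ is ind-proper. It also applies to the $\lambda$-monodromic part of the $I^+$-invariants, whose inclusion has a natural continuous right adjoint.

Finally, $G((t))/P$ is ind-proper. So it is enough to find the right adjoint of the $P$-equivariant functor
\[
a_0:D(P)\underset{K}{\otimes}\sC^{J,X}\to\sC.
\]

\subsection{A closed orbit}

\begin{lemma}\label{closed}
The orbit $\Omega=P\cdot X\subseteq\fu_x^*$ is closed.
\end{lemma}

\begin{proof}
For $d>0$, let $\fm'$ and $L'$ be the centralizers of $\sum_{d'>d}X_{d'}$ in $\fg((t))$ and in $L_x$. Let $\fq'$ be the orthogonal complement of $\fm'$. We show by descending induction on $d$ that the orbit of $X$ modulo $\fg_{x,\geq-d}$ is closed, with stabilizer of the form $L'\ltimes U'$ for some $U'\subseteq U$. This is clear for large $d$.

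To pass to the next quotient, it suffices to study the action of $L'\ltimes U'$ on the fiber over $X$, which is a translate of $\fg_{x,-d}$. The group $U'$ acts on it by translation by the vectors $[u,X]$ with $u\in\on{Lie}U'$. The $\fm'$-component of such a vector has degree greater than $-d$. On the other hand, every element of $\fq'_{x,-d}$ occurs, by inverting $\on{ad}X$ on $\fq'$.

So the orbit in the fiber is $L'\cdot X_d+\fq'_{x,-d}$. It is closed, since $X_d$ is semisimple \cite{Vin}. The new stabilizer contains, and projects onto, the centralizer of $X_d$ in $L'$.
\end{proof}

\subsection{Proof of Lemma \ref{descent}}

We may replace $\sC$ by its invariants for a small open normal subgroup of $P$, so that all groups are finite-dimensional. Regard the source of $a_0$ as the subcategory of $D(P/K)\otimes\sC$ of objects whose fiber at $p$ is equivariant for the $p$-conjugate of $(J,X)$. Then $a_0$ is de Rham pushforward along $P/K$. Let $b_0$ be $!$-pullback to $P/K$ followed by fiberwise averaging.

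By Lemma \ref{splitting}(3), the points of $P$ relevant for $(J,X)$ on both sides lie in $K$. So for $c\in\sC^{J,X}$, the object $b_0(c)$ is supported at the base point of $P/K$, with fiber $c$. By $P$-equivariance, $b_0a_0\simeq\on{id}$.

The other composition $a_0b_0$ is convolution with a $P$-conjugation-equivariant D-module $e$ on $U$, namely the integral over $P/K$ of the conjugates of $\delta=\delta_{J,X}$. Following \cite{BoD}, we compute $e$ by taking logarithms and then Fourier transforms. The transform of $\delta$ is the dualizing complex of $X+\fj_x^\perp\subseteq\fu_x^*$. By Lemma \ref{splitting}(2) and (3), the map
\[
P\times^K(X+\fj_x^\perp)\to\Omega
\]
is an isomorphism. So the transform of $e$ is the dualizing complex of $\Omega$. As $\Omega$ is closed, we obtain a conjugation-equivariant map $\varepsilon:e\to\delta_1$. Let $e'$ be its cone. The transform of $e'$ has vanishing $!$-restriction to $\Omega$.

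We claim that $e'\star\delta\simeq\delta\star e'$ vanishes. This object is equivariant on both sides, so it is supported on $K\cap U$. Let $\exp(v)$ be a point of $K\cap U$. We have $\exp(v)J=\exp(v+\fj_x)$, and $X$ vanishes on $[\fk_x,\fj_x]$. So the fiber of $e'\star\delta$ at $\exp(v)$ equals the fiber at $v$ of the additive convolution of $e'$ and $\delta$ on $\fu_x$. The latter convolution is zero, since its Fourier transform is. This proves the claim.

Let $\sC_\Omega\subseteq\sC$ be the subcategory killed by $e'$. It is $P$-stable and contains $\sC^{J,X}$, so it contains the image of $a_0$. Thus $a_0$ and $b_0$ are inverse equivalences between the source of $a_0$ and $\sC_\Omega$. Moreover, $b_0$ kills $e'\star c$ for every $c\in\sC$, because $\delta\star e'=0$. So $\varepsilon$ makes $e\star-$ right adjoint to the inclusion of $\sC_\Omega$, and $b_0$ is right adjoint to $a_0$. Every construction here is compatible with equivariant functors in $\sC$. \qed

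\section{Constancy}

\subsection{The deformation}

We use ramified coordinates at $x$. Let $\bar\bG\to\bA^1=\on{Spec}k[\epsilon]$ be the deformation to the normal cone of $\bar M\subseteq G$, that is, the dilatation of $G\times\bA^1$ along $\bar M\times\{0\}$. It is a smooth affine group scheme, and its map to $G\times\bA^1$ is an isomorphism away from $0$. Write $\fg=\bar\fm\oplus\bar\fq$ orthogonally. The special fiber of $\bar\bG$ is $\bar M\ltimes\bar\fq$, and its Lie algebra is $\bar\fm[\epsilon]\oplus\epsilon\bar\fq[\epsilon]$.

Let $\bG$ be the group of $h\in\bar\bG((s))$ with $h(\zeta s)=\vartheta h(s)\vartheta^{-1}$. Its fiber is $G((t))$ for $\epsilon\neq0$ and $M((t))\ltimes\fq$ for $\epsilon=0$. It contains $M((t))\times\bA^1$. We pull the level back along $\bG\to G((t))$.

Next we define a central extension. Put $\theta=t\partial_t$ and $\Phi=\sum_dd^{-1}\bar X_dt^{-d}$, so that $\theta\Phi=-X$. The function $h\mapsto\Ad_h\bar X_d-\bar X_d$ on $G$ vanishes along $\bar M$, and its $\bar\fm$-component vanishes there to second order. Hence $h\mapsto\epsilon^{-2}(\Ad_h\Phi-\Phi)$ is a regular $1$-cocycle on $\bG$, with values in the dual $\fm\oplus\epsilon^{-1}\fq$ of its Lie algebra. Its cup product with the logarithmic derivative is a $2$-cocycle
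\[
\beta(g,h)=\big\langle\epsilon^{-2}(\Ad_h\Phi-\Phi),\,g^{-1}\theta(g)\big\rangle.
\]
Let $\widehat\bG=\bG\times\mathbb G_a$ be the resulting central extension. The cocycle vanishes on $M((t))$, which we regard as a subgroup of $\widehat\bG$.

Away from $\epsilon=0$, the cocycle $\beta$ is the coboundary of $\epsilon^{-2}\phi$, where $\phi(g)=\langle\Phi,g^{-1}\theta(g)\rangle$. The differential of $\phi$ at the identity is $X$. So the Lie algebra of $\widehat\bG$ is spanned by $\fm$, $\epsilon\fq$ and a central element $\mathbf c$, with bracket
\begin{equation}\label{bracket}
[u,v]+\epsilon^{-2}\langle X,[u,v]\rangle\,\mathbf c.
\end{equation}
The adjoint action of $M((t))$ preserves these three summands. The fiber of $\widehat\bG$ at $0$ is $M((t))\ltimes\Heis(\fq)$, and the fiber at $1$ splits as $G((t))\times\mathbb G_a$.

For $y\in\sA$, let $\bJ_y\subseteq\bK_y\subseteq\widehat\bG$ be the smooth connected subgroups over $\bA^1$ whose Lie algebras are spanned by
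\[
\fm_{y,>0}\oplus\epsilon\Lambda_y^+\qquad\text{and}\qquad\fm_{y,\geq0}\oplus\epsilon\Lambda_y\oplus k\mathbf c.
\]
At $\epsilon=1$, the group $\bJ_y$ is the graph of $-X$ over $J_y$. So when the center acts by the exponential character, $\bJ_y$-invariants are $(J_y,X)$-invariants. For $n\in\sN$ we have $n\bJ_yn^{-1}=\bJ_{ny}$.

For $u,v\in\Lambda_y$, formula \eqref{bracket} shows that the bracket of $\epsilon u$ and $\epsilon v$ is $\omega(u,v)\mathbf c$ modulo $\on{Lie}\bJ_y$. Therefore
\begin{equation}\label{constantgroup}
\bK_y/\bJ_y=R_y\times\bA^1.
\end{equation}
The inclusions $\bar J_y\subseteq R_z$ and the isomorphisms $R_y\simeq R_{ny}$ induced by $\sN$ are likewise independent of $\epsilon$.

The quotient $\widehat\bG/\bJ_x$ is an ind-scheme of ind-finite type. Indeed, $\bar\bG$ embeds in a split reductive group with quasi-affine quotient \cite[Proposition 1.3]{PR}. By the usual argument \cite[Section 4.5]{BD}, the quotient of $\bar\bG((s))$ by its first congruence subgroup is then of ind-finite type. Our space is an affine bundle over the fixed locus of a cyclic group in that quotient.

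\subsection{Constant objects}

Let $\sE$ be the category of twisted D-modules on the total space of $\widehat\bG/\bJ_x$ on which the center acts by the exponential character. Put $\sE_y=\sE^{\bJ_y}$. These categories are $D(\bA^1)$-linear. We write $\sE_{y,a}$ for the fiber at $a\in\{0,1\}$, and $i_a^!$ for restriction to it.

Convolution relative to $\bA^1$ makes $\sE_x$ monoidal. Its unit $\mathbf 1$ is the dualizing complex of the identity section. By base change, we have monoidal functors
\[
\sH\xleftarrow{\ i_1^!\ }\sE_x\xrightarrow{\ i_0^!\ }\sH^{\on{lin}}.
\]
By \eqref{constantgroup}, the constant group $R_y$ acts on $\sE_y$, and $i_a^!$ is equivariant for this action.

For chambers $y,y'$, put $T_{y',y}=\Av^{\bJ_{y'}}:\sE_y\to\sE_{y'}$. This functor commutes with $\sR$, since $\bK_y\cap\bK_{y'}$ surjects onto $R_\circ\times\bA^1$.

\begin{lemma}\label{gallery}
If no wall separates $y'$ from both $y$ and $y''$, then $T_{y'',y'}T_{y',y}\simeq T_{y'',y}$.
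\end{lemma}

\begin{proof}
The Lie algebra of $\bJ_{y'}$ is topologically spanned by homogeneous $S$-eigenvectors, and by hypothesis each lies in the Lie algebra of $\bJ_y$ or of $\bJ_{y''}$. As the groups are pro-unipotent, $\bJ_{y'}=(\bJ_{y'}\cap\bJ_{y''})(\bJ_{y'}\cap\bJ_y)$. So on $\sE_y$, averaging over $\bJ_{y'}$ agrees with averaging over $\bJ_{y'}\cap\bJ_{y''}$. This is absorbed by $\Av^{\bJ_{y''}}$.
\end{proof}

\begin{lemma}\label{mackey}
Let $a\in\{0,1\}$, and let $y,y'$ be chambers. In the fiber of $\widehat\bG$ at $a$, the category of D-modules equivariant for $\bJ_{y'}$ and $\bJ_y$ is generated by the objects
\[
\sF\star\delta_{\bJ_{y'}}\star\delta_n\star\delta_{\bJ_y},\qquad\sF\in\sR,\ n\in\sN.
\]
If $y$ and $y'$ are adjacent to $z$, the objects supported on $\bK_z$ are generated by those with $n\in\sN\cap P_z^M$.
\end{lemma}

\begin{proof}
All groups in this proof are taken in the fiber at $a$. We first check that such D-modules have vanishing fibers outside $\bK_{y'}M((t))\bK_y$. For $a=1$ this is Lemma \ref{splitting}(3). For $a=0$, consider a point $\exp(u)m$ with $u\in\fq$ and $m\in M((t))$. The fiber there vanishes unless $u$ is $\omega$-orthogonal to $\Lambda_{y'}^+\cap\Ad_m\Lambda_y^+$. This means that $u\in\Lambda_{y'}+\Ad_m\Lambda_y$, as required.

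By the Bruhat decomposition for $M$, only the double cosets $\bK_{y'}n\bK_y$ with $n\in\sN$ contribute, and a bounded set meets finitely many of them. So our category is generated by $*$-extensions from these double cosets. Comparing $S$-weights, we see that $\bK_{y'}\cap\bK_{ny}$ is an extension of $R_\circ$ by $\bJ_{y'}\cap\bJ_{ny}$. Hence $\bJ_{y'}\backslash\bK_{y'}n\bK_y/\bJ_y$ is a unipotent gerbe over $R_\circ$. The $*$-extensions from it are the objects displayed.
\end{proof}

For a chamber $y$ and $n\in\sN$, put
\[
B_{y,n}=T_{y,nx}(n\cdot\mathbf 1)\in\sE_y.
\]

\begin{definition}
The category $\sE_y^c\subseteq\sE_y$ of \emph{constant} objects is the subcategory generated by the $\sF\star B_{y,n}$, with $\sF\in\sR$ and $n\in\sN$.
\end{definition}

Constant objects are preserved by $\sR$. They are also preserved by $\sN$, because $n'\cdot B_{y,n}=B_{n'y,n'n}$. The key point is that they are preserved by everything that happens at a wall.

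\begin{lemma}\label{local}
Let $z$ lie on exactly one wall, and let $y,y'$ be the two chambers adjacent to it. There is an $R_z$-stable subcategory $\sE_z^c\subseteq\sE_z$ whose invariants for $\bar J_y$ and $\bar J_{y'}$ are $\sE_y^c$ and $\sE_{y'}^c$.
\end{lemma}

\begin{proof}
For $n\in\sN$, let $y(n)\in\{y,y'\}$ be the chamber on the same side of the wall as $nx$. Let $\sE_z^c$ be generated under $R_z$ by the objects $B_{y(n),n}$. By symmetry it suffices to compute the $\bar J_y$-invariants.

Lemma \ref{gallery} gives $B_{y,n}=T_{y,y(n)}B_{y(n),n}$. So the invariants contain $\sE_y^c$.

Conversely, the invariants are generated by convolutions of the $B_{y(n),n}$ with D-modules on $R_z$ equivariant for $\bar J_y$ and $\bar J_{y(n)}$. By Lemma \ref{mackey}, they are therefore generated under $\sR$ by the objects
\[
\Av^{\bJ_y}(n'\cdot B_{y(n),n}),\qquad n'\in\sN\cap P_z^M.
\]
Such an $n'$ fixes $z$, so it preserves the wall, and $n'y(n)=y(n'n)$. The displayed object is thus $T_{y,y(n'n)}B_{y(n'n),n'n}=B_{y,n'n}$, which is constant.
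\end{proof}

\begin{corollary}\label{monoidal}
The subcategory $\sE_x^c\subseteq\sE_x$ is monoidal.
\end{corollary}

\begin{proof}
By Lemma \ref{local}, $T_{y',y}$ preserves constant objects when $y$ and $y'$ are adjacent. By Lemma \ref{gallery} applied along a general line segment, every $T_{y',y}$ is a composition of these. Convolution with $B_{x,n}$ is the functor $T_{x,nx}\circ n$, so it preserves constant objects. Finally, $\mathbf 1=B_{x,1}$.
\end{proof}

\subsection{Proof of Lemma \ref{constancy}}

By Corollary \ref{monoidal}, it suffices to show that
\[
f=i_a^!:\sE_y^c\to\sE_{y,a}
\]
is an equivalence for $a\in\{0,1\}$ and every chamber $y$. Its image generates, by Lemma \ref{mackey}. So we need only prove that it is fully faithful.

A superscript $w$ will denote weak $S$-invariants. An $S$-category is recovered as the category of $\mathcal O(S)$-modules in its weak invariants, so we may check full faithfulness there. Call $A\in\sE_y^{c,w}$ \emph{good} if
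\[
\Hom(A,B)\to\Hom(fA,fB)
\]
is an isomorphism for all $B\in\sE_y^{c,w}$. Good objects are closed under shifts, colimits and the action of $\sN$. The category $\sE_y^{c,w}$ is generated by the objects $T_{y,nx}(n\cdot A)$ with $A\in(\sR\star\mathbf 1)^w$. It is therefore enough to prove that these $A$ are good, and that crossing one wall preserves goodness.

\subsubsection{The closed stratum}

Let $\iota$ be the closed embedding of $\bK_x/\bJ_x=R_\circ\times\bA^1$ in $\widehat\bG/\bJ_x$. The objects of $\sR\star\mathbf 1$ are the $\iota_*(\sF\boxtimes\omega_{\bA^1})$ with $\sF\in\sR$.

We claim that $\iota^!B$ has the form $\sF'\boxtimes\omega_{\bA^1}$ for every constant $B$. Since $\bA^1$ is contractible, $-\boxtimes\omega_{\bA^1}$ is fully faithful, so objects of this form are closed under colimits. We may thus take $B=\sF\star B_{x,n}$. If $n\in P_x^M$, the claim is clear. Otherwise $B$ is a $*$-pushforward along a map with image in $\bK_xn\bJ_x$. This set is disjoint from $\bK_x$, so $\iota^!B=0$ by base change.

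The functors $\iota_*$ and $\iota^!$ commute with $f$ and with $S$. So for $A=\iota_*(\sF\boxtimes\omega_{\bA^1})$, both $\Hom(A,B)$ and $\Hom(fA,fB)$ are identified with $\Hom(\sF,\sF')$, and the same holds in weak invariants. Thus $A$ is good.

\subsubsection{Crossing a wall}

Let $y,y',z$ be as in Lemma \ref{local}. The restriction functor $\sE_z^c\to\sE_{z,a}$ is $R_z$-equivariant. By Lemmas \ref{svn} and \ref{wall}, there is an $L_z^M$-equivariant functor $\sD\to\sD'$ which induces $f$ on $N_y$-invariants and on $N_{y'}$-invariants, and $T_{y',y}$ is given by $\Av^{N_{y'}}$. Here we have absorbed the factor $\sW(V_\circ)$ into $\sD$ and $\sD'$.

By Lemma \ref{radon}, on weak $S$-invariants $T_{y',y}$ is built by colimits and shifts from natural functors $\Theta$ that have natural continuous right adjoints $\Theta^R$. By naturality, $\Theta$ and $\Theta^R$ preserve constant objects, and the adjunction commutes with $f$. If $A$ is good and $B$ is constant, we get
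\[
\Hom(\Theta A,B)=\Hom(A,\Theta^RB)\simeq\Hom(fA,\Theta^RfB)=\Hom(f\Theta A,fB).
\]
So each $\Theta A$ is good, and hence so is $T_{y',y}A$.

We conclude that $\sH\leftarrow\sE_x^c\to\sH^{\on{lin}}$ are monoidal equivalences. Both restrict to the identity on $\sR$. \qed

\appendix

\section{Weil categories and intertwining functors}

\subsection{Weil categories}\label{ss:weil}

Let $V$ be a finite-dimensional symplectic vector space, and let $\sW(V)$ be the category of modules over its Weyl algebra. The group $\Sp(V)\ltimes\Heis(V)$ acts on this algebra by affine transformations, with a moment map given by the elements of degree at most two. So it acts strongly on $\sW(V)$. We use two standard properties.

\begin{enumerate}
\item[(W1)] The action functor $D(\Heis(V))\to\End(\sW(V))$ is an equivalence, where the source consists of D-modules with exponential central character. Indeed, both sides are bimodules over the Weyl algebra.
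\item[(W2)] For $h\subseteq V$ isotropic, with orthogonal $h^\omega$, Kashiwara's lemma gives $\sW(V)^h\simeq\sW(h^\omega/h)$. A unipotent subgroup of $\Sp(V)$ which preserves $h$ and acts trivially on $h^\omega/h$ acts trivially on this category. Indeed, its Hamiltonians lie in the left ideal generated by $h$.
\end{enumerate}

Now let $V$ be a symplectic vector space over $F$, with the residue form. Define $\sW(V)$ as the colimit of the $\sW(h^\omega/h)$ over isotropic lattices $h$. The loop group of $\Sp(V)$ acts on $\sW(V)$ at a level $\tau$ equal to $-1/2$ times the determinant twisting of $V$. See \cite[Section 2]{BDFRT}, which rests on \cite{Ras}, and \cite{LL} for the sheaf-theoretic version. The action is again constructed from the moment map, so it extends to the semidirect product with $\Heis(V)$.

Property (W2) persists, for lattices $h$ and pro-unipotent subgroups. So does (W1): each side is the colimit of its subcategories of objects equivariant for $h$ on both sides, and on these the functor is the finite-dimensional one for $h^\omega/h$.

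\begin{lemma}\label{svn}
Let $L$ be a group mapping to $\Sp(V)$, or to its loop group in the second case. Then $\sD\mapsto\sW(V)\otimes\sD$ is an equivalence from $L$-categories at level $\kappa-\tau$ to $L\ltimes\Heis(V)$-categories at level $\kappa$. In the finite-dimensional case, $\tau=0$.
\end{lemma}

\begin{proof}
The action on $\sW(V)\otimes D_{\kappa-\tau}(L)$ commutes with right translations by $L$, so it gives a monoidal functor
\[
D_\kappa(L\ltimes\Heis(V))\to\End(\sW(V))\otimes D_{\kappa-\tau}(L).
\]
As a plain functor, this is the equivalence (W1) tensored with the identity, followed by the shearing automorphism given by the action of $L$ on $\sW(V)$. So it is an equivalence. The category $\sW(V)$ is dualizable and has $\on{Vect}$ as a retract, by (W2) for a Lagrangian. Hence it gives a Morita equivalence between $\End(\sW(V))$ and $\on{Vect}$.
\end{proof}

\subsection{Intertwining functors}

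Let $L$ be a connected reductive group, with Borel subgroups $B=SN$ and $B'=SN'$. For an $L$-category $\sD$, write $\sD^{N,w}$ for the weak $S$-invariants in $\sD^N$. We call a functor \emph{natural} if it is defined compatibly for all $L$-categories $\sD$, or equivalently if it is given by a kernel on $L$.

\begin{lemma}\label{radon}
The category of natural functors $\sD^{N,w}\to\sD^{N',w}$ is generated by functors that have natural continuous right adjoints.
\end{lemma}

\begin{proof}
The forgetful functor $\on{Oblv}$ from $\sD^{N,w}$ to the weak $B$-invariants of $\sD$ is conservative. It has natural continuous adjoints on both sides, given by the homology and cohomology of $\on{Lie}N$. Write $\on{ind}$ for the left adjoint, and use the same notation for $B'$.

Natural functors form the category of D-modules on $L$ that are strongly $N'\times N$-equivariant and weakly $S\times S$-equivariant. Its forgetful functor to $\on{QCoh}(B'\backslash L/B)$ is conservative. So it is generated by the objects induced from perfect complexes $\mathscr G$ on $B'\backslash L/B$. These act by the functors
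\[
\on{ind}\circ(\mathscr G\star^w-)\circ\on{Oblv},
\]
where $\star^w$ is weak convolution. Since $L/B$ is smooth and proper, $\mathscr G\star^w-$ has a right adjoint, given by weak convolution with a Serre dual of $\mathscr G$. All three factors thus have natural continuous right adjoints.
\end{proof}

\end{document}
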